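\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbf W}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\B}{\mathsf B}
\newcommand{\one}{\mathbf 1}
\newcommand{\lr}{\leftrightarrow}

\title{The surface tension exponent of the high-dimensional Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nearest-neighbour Ising model on $\Z^d$ just below its critical temperature. For every $d\geq5$ we prove that the surface tension is of order $(\beta-\beta_c)^{3/2}$, as predicted by van der Waals theory. For $d=4$ we prove this up to logarithmic factors. The classical inequalities of Bricmont, Lebowitz and Pfister only place the exponent between $1$ and $2$. The argument adapts the comparison with a slightly subcritical model through which van Engelenburg, Garban, Panis and Severo \cite{EGPS} computed one-arm exponents for percolation. The main new ingredient is a mean-value inequality for spin correlations, valid at the scale of the correlation length and in the presence of arbitrary obstacles.
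\end{abstract}

\section{Introduction}

Below its critical temperature, the Ising model on $\Z^d$ has two pure phases. An interface between them costs a free energy $\tau(\beta)$ per unit area, called the \emph{surface tension}. Lebowitz and Pfister \cite{LP81} proved that $\tau(\beta)>0$ for every $\beta>\beta_c$. The way it vanishes at the critical point should be governed by an exponent $\mu=\mu(d)$:
\begin{equation}
\tau(\beta)=(\beta-\beta_c)^{\mu+o(1)}\qquad\text{as }\beta\downarrow\beta_c.
\end{equation}
Onsager's solution \cite{Ons44} gives $\mu(2)=1$. Widom's relation $\mu=(d-1)\nu$ \cite{Wid65} is expected for $d\leq4$. In all dimensions $d\geq4$, the prediction is the van der Waals value $\mu=3/2$.

Many other mean-field predictions have been confirmed in these dimensions. They concern the high-temperature susceptibility \cite{Aiz82,AG83}, the magnetisation \cite{AF86,ABF87}, the critical two-point function and the high-temperature correlation length \cite{DP25}, and one-arm probabilities \cite{EGPSIsing}. Much less is known about the geometry of the ordered phase near $\beta_c$. Even for Bernoulli percolation, sharp results of this kind are very recent \cite{GHL26}. For the Ising surface tension, the best bounds we know of come from \cite{BLP80,LP81} and give $1\leq\mu\leq2$.

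In this article we prove that $\mu=3/2$ in every dimension $d\geq4$. The result concerns the nearest-neighbour model and needs no perturbative assumption.

\subsection{Definitions and statement of the results}

Write $x\sim y$ when $x,y\in\Z^d$ are nearest neighbours, and let $\Lambda_k:=[-k,k]^d\cap\Z^d$. Given a finite set $\Lambda\subset\Z^d$ and a boundary condition $\eta$, the Ising model gives the weight
\[
\exp\Big(\beta\sum_{x\sim y,\ \{x,y\}\cap\Lambda\neq\emptyset}\sigma_x\sigma_y\Big)
\]
to each $\sigma\in\{\pm1\}^{\Z^d}$ that agrees with $\eta$ outside $\Lambda$. Each edge is counted once in the sum. The partition function is $Z^\eta_{\Lambda,\beta}$ and the expectation is $\langle\cdot\rangle^\eta_{\Lambda,\beta}$.

We use the boundary condition $+$, and the Dobrushin condition $\pm$, which equals $+1$ on $\{x_1\geq1\}$ and $-1$ on $\{x_1\leq0\}$. The plus state on $\Z^d$ is $\langle\cdot\rangle^+_\beta$. We set $m^*(\beta):=\langle\sigma_0\rangle^+_\beta$ and $\beta_c:=\inf\{\beta:m^*(\beta)>0\}$.

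Let $R_{n,N}:=([-N,N]\times[-n,n]^{d-1})\cap\Z^d$. The surface tension is
\begin{equation}
\tau(\beta):=\lim_{n\to\infty}\lim_{N\to\infty}\frac{F_{n,N}(\beta)}{(2n+1)^{d-1}},\qquad\text{where}\quad F_{n,N}(\beta):=\log\frac{Z^+_{R_{n,N},\beta}}{Z^\pm_{R_{n,N},\beta}}.
\end{equation}
See \cite{BLP80,MMR92} for the existence of the limits. Our first result gives its order of magnitude above four dimensions.

\begin{Thm}\label{thm:main}
Let $d\geq5$. There exist $\eps_0,c,C>0$ such that, for every $0<\eps\leq\eps_0$,
\begin{equation}
c\,\eps^{3/2}\leq\tau(\beta_c+\eps)\leq C\eps^{3/2}.
\end{equation}
\end{Thm}

The earlier estimates rest on two inequalities:
\begin{enumerate}
\item[$(i)$] $\tau(\beta)\leq2\beta\,m^*(\beta)^2$, due to Bricmont, Lebowitz and Pfister \cite{BLP80};
\item[$(ii)$] $\frac{\mathrm d}{\mathrm d\beta}\tau(\beta)\geq2m^*(\beta)^2$, due to Lebowitz and Pfister \cite{LP81}.
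\end{enumerate}
Since $m^*(\beta_c+\eps)^2$ is of order $\eps$ when $d\geq5$, they give $c\eps^2\leq\tau(\beta_c+\eps)\leq C\eps$. Both would be sharp for an interface of thickness one. The actual thickness should be of order $\eps^{-1/2}$, and we improve each inequality by exactly this factor.

Our second result concerns the upper critical dimension.

\begin{Thm}\label{thm:four}
Let $d=4$. There exist $\eps_0,C>0$ such that, for every $0<\eps\leq\eps_0$,
\begin{equation}
\eps^{3/2}|\log\eps|^{-C}\leq\tau(\beta_c+\eps)\leq\eps^{3/2}|\log\eps|^{C}.
\end{equation}
\end{Thm}

We do not identify the power of the logarithm. As a function of the normal direction, the surface tension extends to a convex, homogeneous function with the symmetries of the lattice \cite{MMR92}. Both theorems therefore hold for interfaces of any orientation.

\paragraph{Notation.} We write $|x|$ for the $\ell^\infty$ norm, and $f\lesssim g$ if $f\leq Cg$ for a constant $C$ depending only on $d$. The constants $c,C$ depend only on $d$ and may change from line to line. To treat both theorems at once, we set
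\[
\lambda(t):=1\quad\text{if }d\geq5,\qquad\lambda(t):=\log(1/t)\quad\text{if }d=4.
\]

\subsection{Strategy of the proof}

Fix $R=R_{n,N}$, and give each edge $e$ touching $R$ its own coupling $J_e\geq0$ in place of $\beta$. Let $F(J)$ be the corresponding value of $\log(Z^+/Z^\pm)$, and define
\[
u^+(x):=\langle\sigma_x\rangle^+_{R,J},\qquad u^\pm(x):=\langle\sigma_x\rangle^\pm_{R,J},\qquad D(x,y):=\langle\sigma_x\sigma_y\rangle^+_{R,J}-\langle\sigma_x\sigma_y\rangle^\pm_{R,J}.
\]
For an edge $xy$ one has
\begin{equation}\label{eq:deriv}
\frac{\partial F}{\partial J_{xy}}=D(x,y).
\end{equation}
Our starting point is the following pair of inequalities. Up to the value of the constant, they are the ones behind $(i)$ and $(ii)$. A proof is included in Section~\ref{sec:ghosts}.

\begin{Lem}[\cite{BLP80,LP81}]\label{lem:D}
For all couplings $J\geq0$ and all vertices $x,y$,
\begin{equation}\label{eq:D}
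\big|u^+(x)u^\pm(y)-u^\pm(x)u^+(y)\big|\leq D(x,y)\leq4u^+(x)u^+(y).
\end{equation}
\end{Lem}

Let us recall how they are used. To obtain $(i)$, one lowers to zero the couplings across one hyperplane, after which $F$ vanishes. To obtain $(ii)$, one sums the lower bound over the edges of a vertical line, where it telescopes.

To do better we follow the idea of \cite{EGPS}, which sharpens the entropic method of Dewan and Muirhead \cite{DM23}. There, percolation at scale $n$ is compared with percolation at $p_c-K/n^2$. At this parameter the \emph{sharp length} is smaller than $n$, so a Simon--Lieb inequality gains a fixed factor. The change of parameter is paid for only on the explored cluster, whose mean size is a subcritical susceptibility. We keep this scheme but compute no relative entropy, since the Ising model is not a product measure. The price of the comparison is instead given by \eqref{eq:D} in the upper bound, and by a second moment estimate on a subcritical cluster in the lower bound.

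We now state the results that we take as inputs. Let $T^\Omega_\gamma(x,y)$ be the two-point function of the nearest-neighbour model on $\Omega\subset\Z^d$, with free boundary condition and inverse temperature $\gamma$. For $\gamma<\beta_c$, let $T_\gamma(x):=T^{\Z^d}_\gamma(0,x)$ and $\chi(\gamma):=\sum_xT_\gamma(x)$. Following \cite{DT16,DP25}, define
\[
\varphi_\gamma(S):=\gamma\sum_{\substack{x\in S,\ y\notin S\\x\sim y}}T^S_\gamma(0,x),\qquad L(\gamma):=\min\big\{k\geq1:\exists\,S\subset\Lambda_k,\ 0\in S,\ \varphi_\gamma(S)\leq\tfrac12\big\}.
\]

\begin{Thm}\label{thm:input}
Let $d\geq4$. For every $0<t\leq\beta_c/2$,
\begin{align}
t^{-1}\lesssim\chi(\beta_c-t)&\lesssim t^{-1}\lambda(t)^C,\label{eq:chi}\\
t^{1/2}\lesssim m^*(\beta_c+t)&\lesssim t^{1/2}\lambda(t)^C,\label{eq:m}\\
L(\beta_c-t)&\lesssim t^{-1/2}\lambda(t)^C.\label{eq:L}
\end{align}
Moreover, there exists $C_0\geq1$ such that, for all $\beta\in[\beta_c/2,2\beta_c]$ and $x\in\Z^d$,
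\begin{equation}\label{eq:IR}
\langle\sigma_0\sigma_x\rangle^+_\beta\leq m^*(\beta)^2+C_0(1+|x|)^{2-d}.
\end{equation}
\end{Thm}

\begin{Rem}
(1) For \eqref{eq:chi}, see \cite{Aiz82,AG83}. The upper bound in \eqref{eq:m} is from \cite{AF86} and the lower bound from \cite{ABF87}.

(2) Duminil-Copin and Panis \cite{DP25} prove that $T_\gamma(x)\gtrsim|x|^{2-d}$ for $2\leq|x|\leq cL(\gamma)$, with an extra factor $1/\log|x|$ when $d=4$. Summing over $x$ and using \eqref{eq:chi} gives \eqref{eq:L}.

(3) The estimate \eqref{eq:IR} is the infrared bound \cite{FSS76} in position space. Applying the Fourier bound in a field $h>0$ and letting $h\downarrow0$ gives $\sum_{x\in\Lambda_r}(\langle\sigma_0\sigma_x\rangle_\beta^+-m^*(\beta)^2)\lesssim r^2$. The inequalities of Messager and Miracle-Sol\'e \cite{MM77} make this pointwise.
\end{Rem}

Let $\beta=\beta_c+\eps$. For the upper bound we cut the system gradually. At step $k$, the coupling is lowered to $\beta_c-4^k\eps$ in a slab whose width is of the order of the sharp length at that parameter, namely $2^{-k}\eps^{-1/2}$. Each step halves the magnetisation in the next slab. By \eqref{eq:D}, step $k$ then costs about $2^{-k}\eps^{3/2}$ per unit area. This is done in Section~\ref{sec:upper}.

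For the lower bound, note that \eqref{eq:D} holds for any two points, not just for neighbours. For pairs at distance $\eps^{-1/2}$, the telescoping sum gains a factor $\eps^{-1/2}$. It is therefore enough to compare such pairs with edges. We prove that, for $d\geq5$,
\begin{equation}\label{eq:informal}
\sum_{x\sim y}D(x,y)\gtrsim\eps\sum_{x,y}T_{\beta_c-2\eps}(x-y)D(x,y),
\end{equation}
up to the treatment of the boundary.

In the random current representation, $D(x,y)$ is the weight of configurations in which one point is connected to the top, the other to the bottom, and the two clusters are disjoint. Conditionally on the bottom cluster, the other point contributes a magnetisation $U$ in the complement of that cluster. The key step is the mean-value inequality $U\gtrsim\eps\,T_{\beta_c-2\eps}U$, which holds whatever cluster has been removed (Proposition~\ref{prop:mean}). It can be viewed as a reversed Simon--Lieb inequality; see Panis and Schapira \cite{PS26} for a result in this spirit for percolation. The lower bound is proved in Section~\ref{sec:lower}.

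That proof also uses a form of the Aizenman--Graham inequality \cite{AG83}. For the reader's convenience it is derived in the appendix.

\section{Preliminaries}

We use Griffiths' inequalities freely: correlations are nonnegative, increase with the couplings, and satisfy $\langle\sigma_A\sigma_B\rangle\geq\langle\sigma_A\rangle\langle\sigma_B\rangle$.

\subsection{Random currents}

Consider an Ising model without field on a finite set $V$, with couplings $J\geq0$ and two-point function $G$. For $\Omega\subset V$, let $G_\Omega$ be the two-point function of the model that keeps only the edges inside $\Omega$. By convention $G_\Omega(x,y)=0$ unless $x,y\in\Omega$. The same convention applies to $T^\Omega_\gamma$.

A \emph{current} $\n$ assigns a nonnegative integer to each edge. Its weight is $\mathrm{wt}(\n):=\prod_eJ_e^{\n_e}/\n_e!$, and its set of \emph{sources} $\partial\n$ consists of the vertices at which the total current is odd. Then $\langle\sigma_A\rangle=\sum_{\partial\n=A}\mathrm{wt}(\n)/\sum_{\partial\n=\emptyset}\mathrm{wt}(\n)$. When describing sources we write $xy$ for $\{x\}\triangle\{y\}$, and similarly for more points.

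We will superpose currents of two different models. Let $0\leq J'\leq J$, and let $G'$ be the two-point function for $J'$. Replace each edge $e$ by an \emph{inner} copy with coupling $J'_e$ and an \emph{outer} copy with coupling $J_e-J'_e$. This leaves the model with couplings $J$ unchanged. Let $\n_1$ be a current on all copies and $\n_2$ a current on the inner copies. For a function $\Phi$ of $\n_1+\n_2$, set
\[
\W^{A,B}[\Phi]:=\frac{\sum_{\partial\n_1=A,\ \partial\n_2=B}\Phi(\n_1+\n_2)\,\mathrm{wt}(\n_1)\mathrm{wt}(\n_2)}{\sum_{\partial\n_1=\partial\n_2=\emptyset}\mathrm{wt}(\n_1)\mathrm{wt}(\n_2)}.
\]
The total mass of $\W^{A,B}$ is $\langle\sigma_A\rangle_J\langle\sigma_B\rangle_{J'}$.

Let $K(x)$ be the cluster of $x$ formed by the \emph{inner} edges on which $\n_1+\n_2>0$, and write $x\lr y$ if $y\in K(x)$. The switching lemma \cite{Aiz82,ADS15} states that
\begin{equation}\tag{SW}\label{eq:SW}
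\W^{A,xy}[\Phi]=\W^{A\triangle xy,\emptyset}\big[\Phi\,\one_{x\lr y}\big].
\end{equation}
Indeed, view $\n_1+\n_2$ as a multigraph and $\n_2$ as a subset of its inner edges. Taking the symmetric difference with a fixed inner path from $x$ to $y$ is a bijection between the terms on the two sides.

On the event $\{K(z)=K\}$, the current $\n_2$ vanishes on the edges leaving $K$, and the event does not depend on $\n_2$ outside $K$. Summing over that part of $\n_2$ first gives
\begin{equation}\label{eq:decouple}
\W^{A,xy}[y\notin K(z)]=\W^{A,\emptyset}\big[G'_{V\setminus K(z)}(x,y)\big].
\end{equation}

The next lemma is a form of the Simon--Lieb inequality \cite{Sim80,Lie80,DT16}.

\begin{Lem}\label{lem:SL}
For every $\Omega\subset V$, $x\in\Omega$ and $y\in V$,
\begin{equation}
G(x,y)-G_\Omega(x,y)\leq\sum_{a\in\Omega,\ b\notin\Omega}J_{ab}\,G_\Omega(x,a)\,G(b,y).
\end{equation}
\end{Lem}

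\begin{proof}
Let $J'$ equal $J$ on the edges inside $\Omega$ and $0$ elsewhere. By \eqref{eq:SW}, the left-hand side is $\W^{xy,\emptyset}[y\notin K(x)]$. On this event the total current $\n_1$ leaving $K(x)$ is odd. Hence some outer edge $ab$, with $a\in K(x)\subset\Omega$ and $b\notin\Omega$, carries an odd current.

The sum of the weights over odd values on this edge is $\tanh J_{ab}\leq J_{ab}$ times the sum over even values. Changing the parity does not affect $K(x)$. The left-hand side is thus at most
\[
\sum_{a\in\Omega,\ b\notin\Omega}J_{ab}\,\W^{xyab,\emptyset}[x\lr a],
\]
and \eqref{eq:SW} concludes the proof.
\end{proof}

\subsection{Two disjoint connections}

In this subsection $J'=J$, so there are no outer edges. For $x,y,a,b\in V$, define
\begin{equation}
\Gamma(x,a;y,b):=\W^{xyab,\emptyset}\big[x\lr a,\ y\lr b,\ a\nleftrightarrow b\big].
\end{equation}
Conditioning on one cluster and summing the currents outside it gives
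\begin{equation}\label{eq:Gamma}
\Gamma(x,a;y,b)=\W^{yb,\emptyset}\big[G_{V\setminus K(b)}(x,a)\big]=\W^{xa,\emptyset}\big[G_{V\setminus K(a)}(y,b)\big].
\end{equation}

The following facts are classical \cite{Aiz82,AG83}. The inequality \eqref{eq:Leb} is due to Lebowitz, and \eqref{eq:move} allows us to move a source within its cluster.

\begin{Lem}\label{lem:Gamma}
For all $x,y,z,a,b\in V$,
\begin{align}
\langle\sigma_x\sigma_y\sigma_a\sigma_b\rangle-G(x,y)G(a,b)&=\Gamma(x,a;y,b)+\Gamma(y,a;x,b),\label{eq:sum}\\
G(x,a)G(y,b)-G(y,a)G(x,b)&=\Gamma(x,a;y,b)-\Gamma(y,a;x,b),\label{eq:diff}
\end{align}
\begin{equation}\label{eq:Leb}
\langle\sigma_x\sigma_y\sigma_a\sigma_b\rangle\leq G(x,y)G(a,b)+G(x,a)G(y,b)+G(y,a)G(x,b),
\end{equation}
and
\begin{equation}\label{eq:move}
\W^{yb,\emptyset}\big[\one_{z\in K(b)}\,G_{V\setminus K(b)}(x,a)\big]\leq G(y,z)\,\Gamma(x,a;z,b).
\end{equation}
\end{Lem}

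\begin{proof}
Under $\W^{xyab,\emptyset}$, each cluster contains an even number of the points $x,y,a,b$, counted with multiplicity. So either all four lie in one cluster, or they split into two pairs in one of three ways. By \eqref{eq:SW}, each of the three products on the right of \eqref{eq:Leb} is the weight of the first case plus the weight of the corresponding splitting. This gives \eqref{eq:sum}, \eqref{eq:diff} and \eqref{eq:Leb}.

The left-hand side of \eqref{eq:move} equals $\W^{xyab,\emptyset}[x\lr a,\ y\lr b,\ z\lr b,\ a\nleftrightarrow b]$. Condition on $K(a)$ instead, and apply \eqref{eq:SW} in its complement. The quantity becomes
\[
\W^{xa,\emptyset}\big[G_{V\setminus K(a)}(y,z)\,G_{V\setminus K(a)}(z,b)\big].
\]
Bound the first factor by $G(y,z)$ and use \eqref{eq:Gamma}.
\end{proof}

\subsection{The interface as a model with two extra spins}\label{sec:ghosts}

Identify the vertices outside $R$ with $x_1\geq1$ to a single vertex $\ft$, and those with $x_1\leq0$ to a single vertex $\fb$. Keep the edges touching $R$. Consider the Ising model without field on $V:=R\cup\{\ft,\fb\}$, in which $\sigma_\ft$ and $\sigma_\fb$ are free. Let $\kappa:=G(\ft,\fb)<1$, and abbreviate
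\[
\Gamma(x,y):=\Gamma(x,\ft;y,\fb).
\]
Given $\sigma_\ft=1$, this model is the $+$ measure with probability $\frac{1+\kappa}2$ and the $\pm$ measure with probability $\frac{1-\kappa}2$. Therefore \eqref{eq:sum} reads
\begin{equation}\label{eq:DGamma}
\frac{1-\kappa^2}{2}\,D(x,y)=\Gamma(x,y)+\Gamma(y,x).
\end{equation}
By Griffiths' inequality, $G(x,y)\leq\langle\sigma_x\sigma_y\rangle^+_{R,J}$, and both $G(x,\ft)$ and $G(x,\fb)$ are at most $u^+(x)$.

\begin{proof}[Proof of Lemma \textup{\ref{lem:D}}]
We have
\[
G(x,\ft)=\tfrac{1+\kappa}2u^+(x)+\tfrac{1-\kappa}2u^\pm(x),\qquad G(x,\fb)=\tfrac{1+\kappa}2u^+(x)-\tfrac{1-\kappa}2u^\pm(x).
\]
Hence \eqref{eq:diff} gives
\[
\Gamma(x,y)-\Gamma(y,x)=\tfrac{1-\kappa^2}2\big(u^\pm(x)u^+(y)-u^+(x)u^\pm(y)\big).
\]
Since $\Gamma\geq0$, the lower bound follows from \eqref{eq:DGamma}.

For the upper bound, apply \eqref{eq:Gamma} twice:
\[
\Gamma(x,y)\leq u^+(x)\,\W^{y\fb,\emptyset}[\ft\nleftrightarrow\fb]=u^+(x)\,\Gamma(\ft,y)\leq u^+(x)u^+(y)\,\W^{\emptyset,\emptyset}[\ft\nleftrightarrow\fb].
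\]
The last factor is $1-\kappa^2$ by \eqref{eq:SW}. We conclude with \eqref{eq:DGamma}.
\end{proof}

\subsection{A mixed bubble diagram}

From now on, $d\geq4$ and $\beta=\beta_c+\eps$ with $0<\eps\leq\beta_c/4$. We set
\[
m:=m^*(\beta),\qquad\beta_1:=\beta_c-\eps,\qquad\beta_2:=\beta_c-2\eps,\qquad\chi_i:=\chi(\beta_i),
\]
and
\begin{equation}\label{eq:defB}
\overline G(x):=C_0(1+|x|)^{2-d}+4m^2,\qquad\B:=\sup_{y\in\Z^d}\sum_{x\in\Z^d}T_{\beta_1}(x)\,\overline G(x-y).
\end{equation}
The usual bubble diagram is infinite in the ordered phase. In $\B$, one of the two lines is subcritical, which keeps it finite. Note that $1\leq\B\lesssim\chi_1$.

\begin{Lem}\label{lem:B}
One has $\B\lesssim\lambda(\eps)^C$. Moreover, there exists $\ell=\ell(\beta)$ such that $\langle\sigma_0\rangle^+_{\Lambda_\ell,\beta}\leq2m$ and
\begin{equation}\label{eq:bulk}
\langle\sigma_x\sigma_y\rangle^+_{\Lambda,\beta}\leq\overline G(x-y)\qquad\text{whenever }(x+\Lambda_\ell)\cup(y+\Lambda_\ell)\subset\Lambda.
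\end{equation}
\end{Lem}

\begin{proof}
The constant part of $\overline G$ contributes $4m^2\chi_1\lesssim\lambda(\eps)^C$ to $\B$. For the other part we use $T_{\beta_1}(x)\leq C_0(1+|x|)^{2-d}$. When $d\geq5$, the sum is bounded by the Cauchy--Schwarz inequality. When $d=4$, the same argument bounds the terms with $|x-y|\leq\chi_1$ by $C\log(2+\chi_1)$, and the remaining terms sum to at most $C_0\chi_1^{-1}$.

For the second claim, choose $\ell_1$ with $\langle\sigma_0\rangle^+_{\Lambda_{\ell_1},\beta}\leq2m$. If $|x-y|>2\ell_1+1$, fixing all spins outside $x+\Lambda_{\ell_1}$ and $y+\Lambda_{\ell_1}$ to be $+1$ bounds the correlation by $4m^2$. There are finitely many other values $w$ of $y-x$. Choose $\ell\geq\ell_1$ so large that $\langle\sigma_0\sigma_w\rangle^+_{\Lambda_\ell,\beta}\leq\langle\sigma_0\sigma_w\rangle^+_\beta+m^2$ for each of them, and apply \eqref{eq:IR}.
\end{proof}

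\section{The upper bound}\label{sec:upper}

\begin{proof}[Proof of the upper bounds in Theorems \textup{\ref{thm:main}} and \textup{\ref{thm:four}}]
Let $s_k:=4^k\eps$, and let $k_*$ be the largest integer with $s_{k_*}\leq\beta_c/2$. For $0\leq k\leq k_*$, put $L_k:=L(\beta_c-s_k)$, and choose $S_k\subset\Lambda_{L_k}$ containing $0$ with $\varphi_{\beta_c-s_k}(S_k)\leq1/2$. Define nested slabs $\mathbb S_k:=\{x:|x_1|\leq h_k\}$ by
\[
h_{k_*+1}:=1,\qquad h_k:=h_{k+1}+L_k+1.
\]

Let $J^{(0)}\equiv\beta$. For $0\leq k\leq k_*$, obtain $J^{(k+1)}$ from $J^{(k)}$ by setting the coupling to $\beta_c-s_k$ on every edge inside $\mathbb S_k$. Finally, obtain $J^{(k_*+2)}$ by setting it to $0$ on the edges between $\{x_1=0\}$ and $\{x_1=1\}$. For every $0\leq k\leq k_*+1$, the difference $J^{(k)}-J^{(k+1)}$ takes values in $[0,2s_k]$ and is supported on edges inside $\mathbb S_k$. Flipping all spins with $x_1\leq0$ shows that $F(J^{(k_*+2)})=0$.

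Let $\ell$ be given by Lemma \ref{lem:B}, and take $n,N>\ell+2h_0$. Let $u_k$ be the magnetisation $u^+$ for the couplings $J^{(k)}$, and set
\[
V_k:=\{x\in\mathbb S_k:x+\Lambda_{\ell+h_0-h_k}\subset R\},\qquad a_k:=\max_{x\in V_k}u_k(x).
\]
We claim that
\begin{equation}\label{eq:halving}
a_k\leq2^{1-k}m\qquad\text{for }0\leq k\leq k_*+1.
\end{equation}
This holds for $k=0$ by the choice of $\ell$. Let $k\leq k_*$ and $x\in V_{k+1}$. Then $x+\Lambda_{L_k+1}\subset V_k$, so $J^{(k+1)}=\beta_c-s_k$ on all edges touching $x+S_k$. Apply Lemma~\ref{lem:SL} with $\Omega=x+S_k$, and with $y$ the vertex obtained by identifying all of $R^c$. This gives
\[
u_{k+1}(x)\leq\varphi_{\beta_c-s_k}(S_k)\max_{V_k}u_{k+1}\leq\tfrac12a_k,
\]
where we used $u_{k+1}\leq u_k$. This proves \eqref{eq:halving}.

We now interpolate linearly between $J^{(k)}$ and $J^{(k+1)}$. By \eqref{eq:D} and monotonicity, $D\leq4a_k^2$ along the interpolation on every edge inside $V_k$. There are at most $Ch_k(2n+1)^{d-1}$ such edges. The other modified edges number $O_\beta(n^{d-2})$, and $D\leq2$ on them. Since $s_ka_k^2\leq4\eps m^2$, \eqref{eq:deriv} gives
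\[
F(J^{(k)})-F(J^{(k+1)})\leq C\eps m^2h_k(2n+1)^{d-1}+O_\beta(n^{d-2}).
\]
Summing over $k$ and letting $N$ and then $n$ tend to infinity, we obtain
\begin{equation}
\tau(\beta)\lesssim\eps m^2\sum_{k=0}^{k_*+1}h_k\lesssim\eps m^2\sum_{k=0}^{k_*}(k+1)L_k.
\end{equation}
By \eqref{eq:L}, $L_k\lesssim2^{-k}\eps^{-1/2}\lambda(\eps)^C$. Together with \eqref{eq:m}, this yields $\tau(\beta)\lesssim\eps^{3/2}\lambda(\eps)^C$.
\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{A mean-value inequality}

The following proposition makes no assumption on the shape of $\Omega$. Its hypotheses remain true when any set of vertices is deleted from the model.

\begin{Prop}\label{prop:mean}
Consider an Ising model without field on a finite set $V$, with couplings $J\geq0$ and two-point function $G$. Let $\Omega\subset V\cap\Z^d$. Assume that, for all $x,y\in\Omega$,
\[
J_{xy}\geq\beta_c\quad\text{if }x\sim y,\qquad\text{and}\qquad G(x,y)\leq\overline G(x-y).
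\]
Then, for every $o\in V$ and $x\in\Omega$,
\begin{equation}\label{eq:mean}
\sum_{y\in\Omega}T^\Omega_{\beta_2}(x,y)\,G(y,o)\lesssim\B^2\chi_1\,G(x,o).
\end{equation}
\end{Prop}

The ratio of the left-hand side to $G(x,o)$ is the mean size of a cluster of currents. We bound the second moment of this size by the derivative of its mean with respect to the subcritical parameter, and then integrate. The treatment of the second moment is modelled on \cite[Appendix~A]{ADC21}, where both currents come from the same model. Taking one of them subcritical is what makes the estimate useful in the ordered phase.

\begin{proof}
Write $U:=G(\cdot,o)$. If $U(x)=0$, then $U$ vanishes on the connected component of $x$ in $\Omega$ and there is nothing to prove. So assume that $U(x)>0$.

Fix $\gamma\in[\beta_2,\beta_1]$. Let $J'$ equal $\gamma$ on the nearest-neighbour edges inside $\Omega$, and $0$ elsewhere. Write $T:=T^\Omega_\gamma$, viewed as a matrix indexed by $\Omega$. All sums below are over $\Omega$. Since $T(y,z)\leq T_{\beta_1}(y-z)$, for all $v,y\in\Omega$ we have
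\begin{equation}\label{eq:norms}
\sum_zT(v,z)\leq\chi_1,\qquad\sum_zT(v,z)G(z,y)\leq\B,\qquad\sum_zT(v,z)^2\leq\B.
\end{equation}

\medskip\noindent\textbf{Step 1. The first moment.}
Let $\mathbf E$ denote expectation under the probability measure $\W^{xo,\emptyset}/U(x)$. By \eqref{eq:SW}, $\W^{xo,\emptyset}[y\in K(x)]=T(x,y)U(y)$. Hence
\begin{equation}
Q(\gamma):=\frac{(TU)(x)}{U(x)}=\mathbf E\big[|K(x)|\big].
\end{equation}
The function $U$ does not depend on $\gamma$, so $Q$ is smooth and nondecreasing. We must show that $Q(\beta_2)\lesssim\B^2\chi_1$.

\medskip\noindent\textbf{Step 2. The second moment.}
We first observe that, for every $K\subset\Omega$,
\begin{equation}\label{eq:obstacle}
T(x,y)-T^{\Omega\setminus K}_\gamma(x,y)\lesssim\sum_{v\in K}T(x,v)T(v,y).
\end{equation}
If $x\in K$, the term $v=x$ suffices. If $x\notin K$, apply Lemma~\ref{lem:SL} and use that $T(x,v)\geq T(x,a)\tanh\gamma$ for $a\sim v$.

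Let $y,z\in\Omega$. Using successively \eqref{eq:SW}, \eqref{eq:decouple}, \eqref{eq:obstacle} and \eqref{eq:SW} again, we find
\begin{align*}
\W^{xo,\emptyset}[y,z\in K(x)]&=\W^{yo,xy}[y\in K(z)]\\
&=\W^{yo,\emptyset}\Big[T(x,y)-T_\gamma^{\Omega\setminus K(z)}(x,y)\Big]\\
&\lesssim\sum_vT(x,v)T(v,y)\,\W^{yo,\emptyset}[v\in K(z)]\\
&=\sum_vT(x,v)T(v,y)T(v,z)\,\langle\sigma_y\sigma_o\sigma_v\sigma_z\rangle_J.
\end{align*}
By \eqref{eq:Leb}, the four-point function is at most
\[
U(y)G(v,z)+U(z)G(v,y)+U(v)G(y,z).
\]
We sum over $y$ and $z$ and use \eqref{eq:norms}. Each of the first two terms contributes at most $\B\,(T^2U)(x)$. The third contributes at most $\B\chi_1(TU)(x)$. Therefore
\begin{equation}\label{eq:second}
\mathbf E\big[|K(x)|^2\big]\lesssim\B\,\frac{(T^2U)(x)}{U(x)}+\B\chi_1Q(\gamma).
\end{equation}

\medskip\noindent\textbf{Step 3. A differential inequality.}
By Lemma~\ref{lem:AG} and \eqref{eq:norms}, one has $T^2\leq\B\,(T+\gamma\,\partial_\gamma T)$ entry by entry. We insert this in \eqref{eq:second}, and use $Q^2\leq\mathbf E[|K(x)|^2]$ and $\B\lesssim\chi_1$. This gives a constant $C_1=C_1(d)$ such that
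\begin{equation}\label{eq:riccati}
Q(\gamma)^2\leq C_1\B^2Q'(\gamma)+C_1\B\chi_1Q(\gamma)\qquad\text{for all }\gamma\in[\beta_2,\beta_1].
\end{equation}
If $Q(\beta_2)\leq2C_1\B\chi_1$, we are done. Otherwise $Q>2C_1\B\chi_1$ on the whole interval, and \eqref{eq:riccati} gives $-(1/Q)'\geq1/(2C_1\B^2)$. Integrating over this interval of length $\eps$, we get $Q(\beta_2)\leq2C_1\B^2/\eps$. This is at most $C\B^2\chi_1$ by \eqref{eq:chi}.
\end{proof}

\subsection{From distant pairs to edges}

We return to the box $R=R_{n,N}$, with all couplings equal to $\beta$. Let $\ell$ be given by Lemma~\ref{lem:B}, and set $\Omega:=R_{n-\ell,N-\ell}$. The next result is the precise form of \eqref{eq:informal}.

\begin{Prop}\label{prop:edges}
For all $n,N>\ell$,
\begin{equation}
\sum_{x,y\in\Omega}T^\Omega_{\beta_2}(x,y)\,D(x,y)\lesssim\B^3\chi_1\,F'_{n,N}(\beta).
\end{equation}
\end{Prop}

\begin{proof}
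We work with the model on $V=R\cup\{\ft,\fb\}$ from Section~\ref{sec:ghosts}, and with $J'=J$. By \eqref{eq:bulk}, $G(x,y)\leq\overline G(x-y)$ on $\Omega$. Write $T^A:=T^A_{\beta_2}$.

Fix $y\in\Omega$ and a set $K\subset V$ containing $y$. Let $U_K:=G_{V\setminus K}(\cdot,\ft)$. This function vanishes on $K$, and vanishes identically if $\ft\in K$. For $x\in\Omega\setminus K$, Lemma~\ref{lem:SL} gives
\[
T^\Omega(x,y)\leq\beta_2\sum_{\substack{a\in\Omega\setminus K,\ b\in\Omega\cap K\\a\sim b}}T^{\Omega\setminus K}(x,a)\,T^\Omega(b,y).
\]
We multiply by $U_K(x)$ and sum over $x$. When $\ft\notin K$, Proposition~\ref{prop:mean} applies to the model on $V\setminus K$, the set $\Omega\setminus K$ and $o=\ft$. In all cases we obtain
\begin{equation}\label{eq:flux}
\sum_{x\in\Omega}T^\Omega(x,y)\,U_K(x)\lesssim\B^2\chi_1\sum_{\substack{a,b\in\Omega\\a\sim b}}T^\Omega(b,y)\,\one_{b\in K}\,U_K(a).
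\end{equation}

Now take $K=K(\fb)$ and integrate against $\W^{y\fb,\emptyset}$, under which $y\in K(\fb)$. Using \eqref{eq:Gamma} on the left and \eqref{eq:move} on the right, we get
\[
\sum_{x\in\Omega}T^\Omega(x,y)\,\Gamma(x,y)\lesssim\B^2\chi_1\sum_{\substack{a,b\in\Omega\\a\sim b}}T^\Omega(b,y)\,G(y,b)\,\Gamma(a,b).
\]
Since $\sum_{y\in\Omega}T^\Omega(b,y)G(y,b)\leq\B$, summing over $y$ yields
\[
\sum_{x,y\in\Omega}T^\Omega(x,y)\,\Gamma(x,y)\lesssim\B^3\chi_1\sum_{\substack{a,b\in\Omega\\a\sim b}}\Gamma(a,b).
\]
Both sums are over ordered pairs with symmetric weights. By \eqref{eq:DGamma} we may therefore replace $\Gamma$ by $D$ on both sides. Finally, $F'_{n,N}(\beta)$ is the sum of $D$ over all edges touching $R$, and $D\geq0$.
\end{proof}

\subsection{Conclusion}

It remains to carry out the telescoping argument of \cite{LP81} with long steps.

\begin{Lem}\label{lem:telescope}
If $\eps$ is small enough, then
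\begin{equation}
\liminf_{n\to\infty}\liminf_{N\to\infty}\frac1{(2n+1)^{d-1}}\sum_{x,y\in\Omega}T^\Omega_{\beta_2}(x,y)\,D(x,y)\gtrsim m^2\chi_2^{3/2}.
\end{equation}
\end{Lem}

\begin{proof}
Let $r:=u^\pm/u^+$. Since $u^+\geq m$, Lemma~\ref{lem:D} gives
\begin{equation}\label{eq:ratio}
D(x,y)\geq m^2\,|r(x)-r(y)|.
\end{equation}

We first check that, for fixed $n$ and uniformly in $N$,
\begin{equation}\label{eq:ends}
r(x)\geq1-o(1)\ \text{ as }x_1\to+\infty,\qquad r(x)\leq-1+o(1)\ \text{ as }x_1\to-\infty.
\end{equation}
Under the $\pm$ measure, reveal the layers of $R$ at heights $1,2,\ldots,x_1-1$ in this order. Each has conditional probability at least $q=q(n,\beta)>0$ of carrying only plus spins. Above the first such layer, the conditional law is a plus measure in a smaller box, under which $\sigma_x$ has mean at least $u^+(x)$. Hence $u^\pm(x)\geq u^+(x)-2(1-q)^{x_1-1}$. This gives the first claim, and the second follows in the same way after flipping the spins.

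Fix $\rho\geq1$. Choose $\ell'\geq\rho$ such that $T^{\Lambda_{\ell'}}_{\beta_2}(0,w)\geq\frac12T_{\beta_2}(w)$ for all $w\in\Lambda_\rho$. Let
\[
X:=\{x\in\Z^d:|x_1|\leq N/2,\ |x_i|\leq n-\ell-\ell'-\rho\ \text{ for }i\geq2\}.
\]
For $N$ large, $x\in X$ and $w\in\Lambda_\rho$, both $x+\Lambda_{\ell'}$ and $x+w+\Lambda_{\ell'}$ lie in $\Omega$. Put $\bar w:=(w_1,-w_2,\ldots,-w_d)$, so that $w+\bar w=2w_1\mathbf e_1$ and $T_{\beta_2}(\bar w)=T_{\beta_2}(w)$. Each ordered pair of vertices appears at most twice on the right of the first line below, so
\begin{align*}
\sum_{x,y\in\Omega}T^\Omega_{\beta_2}(x,y)D(x,y)&\geq\frac14\sum_{\substack{w\in\Lambda_\rho\\w_1\geq1}}T_{\beta_2}(w)\sum_{x\in X}\big(D(x,x+w)+D(x+w,x+w+\bar w)\big)\\
&\geq\frac{m^2}4\sum_{\substack{w\in\Lambda_\rho\\w_1\geq1}}T_{\beta_2}(w)\sum_{x\in X}\big(r(x+2w_1\mathbf e_1)-r(x)\big),
\end{align*}
where the second line uses \eqref{eq:ratio}. Along each vertical line of $X$ the last sum telescopes. By \eqref{eq:ends}, it is at least $4w_1-o(1)$ as $N\to\infty$.

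We let $N$, then $n$, then $\rho$ tend to infinity. The quantity in the statement is at least
\[
m^2\sum_{w:\,w_1\geq1}T_{\beta_2}(w)\,w_1\geq\frac{m^2}{2d}\sum_wT_{\beta_2}(w)\,|w|.
\]
By \eqref{eq:IR}, $\sum_{|w|\leq k}T_{\beta_2}(w)\lesssim k^2$ for $k\geq1$. For $\eps$ small, the points with $|w|>c\chi_2^{1/2}$ therefore carry at least half of $\chi_2$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \textup{\ref{thm:main}} and \textup{\ref{thm:four}}]
Proposition~\ref{prop:edges} and Lemma~\ref{lem:telescope} show that, for every small $\eps>0$,
\begin{equation}
\liminf_{n\to\infty}\liminf_{N\to\infty}\frac{F'_{n,N}(\beta_c+\eps)}{(2n+1)^{d-1}}\gtrsim\frac{m^2\chi_2^{3/2}}{\B^3\chi_1}\gtrsim\eps^{1/2}\lambda(\eps)^{-C}.
\end{equation}
The last step uses \eqref{eq:chi}, \eqref{eq:m} and Lemma~\ref{lem:B}. Since $F_{n,N}(0)=0$ and $F'_{n,N}\geq0$, Fatou's lemma gives
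\[
\tau(\beta_c+\eps)\gtrsim\int_{\eps/2}^{\eps}t^{1/2}\lambda(t)^{-C}\,\mathrm dt\gtrsim\eps^{3/2}\lambda(\eps)^{-C}.
\]
This is the claim for $d\geq5$. For $d=4$, the multiplicative constants here and in Section~\ref{sec:upper} are absorbed by increasing $C$.
\end{proof}

\appendix

\section{The Aizenman--Graham inequality}

The following inequality is a summed form of the one in \cite{AG83}. We include the proof because we need it pointwise and on arbitrary subgraphs.

\begin{Lem}\label{lem:AG}
Let $\Omega\subset\Z^d$ be finite and $\gamma>0$. Write $T:=T^\Omega_\gamma$ and $B:=\max_{v\in\Omega}\sum_{y\in\Omega}T(v,y)^2$. For all $x,z\in\Omega$,
\begin{equation}
\sum_{y\in\Omega}T(x,y)T(y,z)\leq B\big(T(x,z)+\gamma\,\partial_\gamma T(x,z)\big).
\end{equation}
\end{Lem}

\begin{proof}
Take $V=\Omega$, with $J=J'=\gamma$ on nearest-neighbour edges. Write
\[
T(x,y)T(y,z)=\W^{yz,\emptyset}[T(x,y)],
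\]
and note that $y\in K:=K(z)$ under this measure. By \eqref{eq:SW}, the event $\{x\in K\}$ contributes $T(x,y)^2T(x,z)$. On the event $\{x\notin K\}$, Lemma~\ref{lem:SL} gives
\[
T(x,y)\leq\gamma\sum_{a\sim b}\one_{b\in K}\,T_\gamma^{\Omega\setminus K}(a,x)\,T(b,y),
\]
where the sum is over ordered pairs in $\Omega$. By \eqref{eq:move}, this event contributes at most
\[
\gamma\sum_{a\sim b}T(b,y)^2\,\Gamma(a,x;b,z).
\]
We sum over $y$, and note that $\sum_{a\sim b}\Gamma(a,x;b,z)=\partial_\gamma T(x,z)$ by \eqref{eq:sum}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz82} M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II. \emph{Comm. Math. Phys.} 86 (1982).

\bibitem{ABF87} M.~Aizenman, D.~J.~Barsky and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).

\bibitem{ADC21} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021).

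\bibitem{ADS15} M.~Aizenman, H.~Duminil-Copin and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.} 334 (2015).

\bibitem{AF86} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44 (1986).

\bibitem{AG83} M.~Aizenman and R.~Graham. On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. \emph{Nuclear Phys. B} 225 (1983).

\bibitem{BLP80} J.~Bricmont, J.~L.~Lebowitz and C.-E.~Pfister. On the surface tension of lattice systems. \emph{Ann. New York Acad. Sci.} 337 (1980).

\bibitem{DM23} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. \emph{Probab. Theory Related Fields} 185 (2023).

\bibitem{DP25} H.~Duminil-Copin and R.~Panis. New lower bounds for the (near) critical Ising and $\varphi^4$ models' two-point functions. \emph{Comm. Math. Phys.} 406 (2025).

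\bibitem{DT16} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{EGPS} D.~van Engelenburg, C.~Garban, R.~Panis and F.~Severo. One-arm exponents of high-dimensional percolation revisited. arXiv:2510.21595.

\bibitem{EGPSIsing} D.~van Engelenburg, C.~Garban, R.~Panis and F.~Severo. One-arm exponents of the high-dimensional Ising model. Preprint, 2025.

\bibitem{FSS76} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).

\bibitem{GHL26} C.~Gu, T.~Hutchcroft and X.~Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.

\bibitem{LP81} J.~L.~Lebowitz and C.-E.~Pfister. Surface tension and phase coexistence. \emph{Phys. Rev. Lett.} 46 (1981).

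\bibitem{Lie80} E.~H.~Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77 (1980).

\bibitem{MM77} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977).

\bibitem{MMR92} A.~Messager, S.~Miracle-Sol\'e and J.~Ruiz. Convexity properties of the surface tension and equilibrium crystals. \emph{J. Stat. Phys.} 67 (1992).

\bibitem{Ons44} L.~Onsager. Crystal statistics. I. A two-dimensional model with an order-disorder transition. \emph{Phys. Rev.} 65 (1944).

\bibitem{PS26} R.~Panis and B.~Schapira. On reversing the Simon--Lieb inequality in high-dimensional percolation. arXiv:2605.30299.

\bibitem{Sim80} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77 (1980).

\bibitem{Wid65} B.~Widom. Surface tension and molecular correlations near the critical point. \emph{J. Chem. Phys.} 43 (1965).

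\end{thebibliography}
\end{document}
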